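\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainA}{Theorem~\ref{thm:main}}
\newtheorem*{mainB}{Corollary~\ref{cor:total}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf C}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\HH}{\mathbb H}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\DeclareMathOperator{\Hilb}{Hilb}
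\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ehr}{Ehr}
\DeclareMathOperator{\ch}{ch}

\title{The nabla operator and the syzygies of diagonal harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The bigraded Hilbert series of the diagonal coinvariant ring $DR_n$ is a sum over parking functions, and also a $(q,t)$-Ehrhart function of a flow polytope. It records only the alternating sum of the terms in a minimal free resolution of $DR_n$. We determine each term, with its bigrading and its action of the symmetric group. The multiplicities are the hook coefficients of $\nabla s_\lambda$, for partitions $\lambda$ of $n+1$. It follows that the Koszul homology of $DR_n$ is the restriction of a representation of $\Sym_{n+1}$, and that the total Betti numbers are sums of determinants of Schr\"oder polynomials.
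\end{abstract}

\maketitle

\section{Introduction}

The \emph{diagonal coinvariant ring}
\[
DR_n=\CC[\x,\y]\Big/\Big(\sum_{i=1}^n x_i^ay_i^b \;:\; a+b>0\Big),\qquad \CC[\x,\y]=\CC[x_1,y_1,\dots,x_n,y_n],
\]
is dual to the space $DH_n$ of diagonal harmonics. It is bigraded, and the symmetric group $\Sym_n$ acts on it. Its dimension is $(n+1)^{n-1}$, and its character is given by the operator $\nabla$ of Bergeron and Garsia.

\begin{theorem}[Haiman \cite{Hai02}]
The bigraded Frobenius series of $DR_n$ is $\nabla e_n$.
\end{theorem}

Carlsson and Mellit \cite{CM1} expanded this series over parking functions, and Carlsson and Oblomkov \cite{CO} found a monomial basis. Haglund \cite{Hag} wrote the Hilbert series as a weighted sum over Tesler matrices. Liu, M\'esz\'aros and Morales \cite{LMM} studied this sum as a $(q,t)$-Ehrhart function of the flow polytope of the complete graph, and extended it to threshold graphs.

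These results describe $DR_n$ as a graded vector space or representation. To describe it as a quotient of $\CC[\x,\y]$, one needs its relations, the relations among them, and so on. The $i$th term of its minimal free resolution is $\CC[\x,\y]\otimes T_i$, where
\[
T_i=\Tor_i^{\CC[\x,\y]}(DR_n,\CC),\qquad 0\le i\le 2n .
\]
The character of $DR_n$ determines only $\sum_i(-1)^iT_i$, and this sum has cancellation already for $n=2$. The two ends of the resolution are known. The space $T_1$ is spanned by the polarized power sums of degree at most $n$. The space $T_{2n}$ is a shift of the socle, whose Hilbert series is the $q,t$-Catalan number by Haiman's operator theorem \cite{Hai02}. We know of no earlier formula, proved or conjectured, for the terms in between.

Our main result gives all the terms. For a partition $\lambda$, let
\[
\iota(\lambda)=\sum_r\min(\lambda_r,\,r-1)
\]
be the number of cells of $\lambda$ strictly below the main diagonal. Let $h_1^\perp s_\lambda$ be the Frobenius character of the restriction of the irreducible module $V_\lambda$ to the next smaller symmetric group.

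\begin{mainA}
For every $n\geq1$,
\[
\sum_{i} z^i\,\Frob_{q,t}(T_i)=\sum_{\lambda\vdash n+1}\ \sum_{k=0}^{n}(-1)^{\iota(\lambda)}z^{\iota(\lambda)+k}\,
\big\langle\nabla s_{\lambda'},\,s_{(n+1-k,1^k)}\big\rangle\; h_1^\perp s_\lambda .
\]
Each polynomial $(-1)^{\iota(\lambda)}\langle\nabla s_{\lambda'},s_{(n+1-k,1^k)}\rangle$ is the character of a representation of $GL_2$, so the sum is free of cancellation. In particular, every bigraded component of every $T_i$ is the restriction of a representation of $\Sym_{n+1}$.
\end{mainA}

The last property fails for $DR_n$ itself: the component of $DR_4$ in bidegree $(1,0)$ is irreducible of dimension $3$, and $\Sym_5$ has no irreducible representation of that dimension. The polynomials in the theorem have a positive expansion over nested lattice paths, by the formula for $\nabla s_\lambda$ conjectured by Loehr and Warrington \cite{LW} and proved in \cite{BHMPS}; see also \cite{CL}. Thus the Betti numbers of $DR_n$ have a combinatorial interpretation. At $q=t=1$ we obtain a closed formula.

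\begin{mainB}
Let $E_m(z)=\sum_k\frac1{k+1}\binom mk\binom{m+k}{k}z^k$ for $m\geq0$, and let $E_m=0$ for $m<0$. Then
\[
\sum_i z^i\dim T_i=\frac1{1+z}\sum_{\lambda\vdash n+1}(-z)^{\iota(\lambda)}\,\dim V_\lambda\cdot\det\big(E_{\lambda_r-r+c}(z)\big)_{1\le r,c\le\ell(\lambda)} .
\]
\end{mainB}

The proof takes place on the Hilbert scheme of $n+1$ points in the plane. We resolve $DR_n$ by a Koszul complex, a variant of the one that Haiman used for the punctual Hilbert scheme \cite{Hai98,Hai02}, and we show that the resulting spectral sequence for $\Tor$ degenerates. This requires a vanishing theorem for the Koszul homology of the Procesi bundle, which we also prove (Theorem~\ref{thm:conc}). It says that each $V_\lambda$ occurs in a single homological degree. Carlsson and Mellit \cite{CM2} conjectured such a pattern for a related family of modules, in order to explain the sign of $\nabla s_\lambda$ predicted in \cite{BGHT}.

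The paper is organized as follows. Section~\ref{sec:prelim} collects background and two dimension estimates. Section~\ref{sec:recip} proves a reciprocity between two Hilbert schemes, which Section~\ref{sec:koszul} uses to prove the vanishing theorem. Section~\ref{sec:betti} calculates the Betti numbers, for $DR_n$ and for a larger family of modules. Section~\ref{sec:flows} relates that family to flow polytopes of threshold graphs.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Hilbert scheme}

Let $R=\CC[x,y]$ and $\m=(x,y)$. The Hilbert scheme $H_N$ of ideals of colength $N$ in $R$ is smooth of dimension $2N$. The Hilbert--Chow map $H_N\to(\CC^2)^N/\Sym_N$ is projective. Its fiber over the origin is the punctual Hilbert scheme $Z_N$, of dimension $N-1$. Every fiber is, as a variety, a product of punctual Hilbert schemes.

Let $\cI$ be the universal ideal sheaf on $H_N\times\CC^2$, and let $\cJ=\cJ_N$ be its direct image on $H_N$. There is an exact sequence of flat $\cO$-modules
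\begin{equation}\label{eq:JB}
0\to\cJ\to R\otimes\cO\to B\to0,
\end{equation}
where $B$ is the tautological bundle, with fibers $R/I$. The line bundle $\cO(1)=\det B$ is ample. The trace splits $B$ as $\cO\oplus B'$, with $B'$ of rank $N-1$.

The \emph{isospectral Hilbert scheme} $X_N$ is the reduced fiber product of $H_N$ and $(\CC^2)^N$ over $(\CC^2)^N/\Sym_N$. We write $v_i=(x_i,y_i)$ for its $N$ points and $S=R^{\otimes N}$ for the coordinate ring of $(\CC^2)^N$. The \emph{Procesi bundle} $P=P_N$ is the direct image of $\cO_{X_N}$ on $H_N$. Each $v_i$ lies in the universal subscheme, so $P$ is an $\Sym_N$-equivariant quotient of $B^{\otimes N}$.

\begin{theorem}[Haiman \cite{Hai01,Hai02}]\label{thm:haiman}
\leavevmode
\begin{enumerate}[(a)]
\item The scheme $X_N$ is irreducible and Gorenstein, and $P$ is locally free. The sign component of $P$ is $\cO(1)$. Multiplication followed by projection to this component is a perfect pairing $P\otimes P\to\cO(1)$.
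\item For $l\geq0$ we have $H^i(H_N,P\otimes B^{\otimes l})=0$ for $i>0$. The natural map $S\otimes R^{\otimes l}\to H^0(H_N,P\otimes B^{\otimes l})$ is surjective. It identifies the target with the coordinate ring $R(N,l)$ of the reduced scheme
\[
\{(v,u)\in(\CC^2)^N\times(\CC^2)^l:\text{ each $u_k$ equals some $v_i$}\}.
\]
\item The fiber of $P$ at the monomial ideal $I_\mu$ has Frobenius series $\widetilde H_\mu$, the modified Macdonald polynomial.
\end{enumerate}
\end{theorem}

\subsection{Symmetric functions}

We follow \cite{GH,BGHT}. Put $M=(1-q)(1-t)$. For a partition $\mu$, let $B_\mu$ and $T_\mu$ be the sum and the product of the monomials $q^{c-1}t^{r-1}$ over the cells $(r,c)$ of $\mu$. Let $w_\mu=\prod(q^a-t^{\ell+1})(t^\ell-q^{a+1})$, where the product is over the cells, with arm $a$ and leg $\ell$. The operators $\nabla$ and $\Delta_{e_1}$ multiply $\widetilde H_\mu$ by $T_\mu$ and by $B_\mu$. For $\mu\vdash N$ we have the standard identities
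\begin{equation}\label{eq:cauchy}
e_N\Big[\frac{\mathsf{XY}}M\Big]=\sum_{\mu\vdash N}\frac{\widetilde H_\mu[\mathsf X]\,\widetilde H_\mu[\mathsf Y]}{w_\mu},
\qquad
\langle\widetilde H_\mu,s_{(N-k,1^k)}\rangle=e_k[B_\mu-1].
\end{equation}
For a torus-equivariant vector bundle $\cG$ on $H_N$, the localization formula \cite{Hai98,Hai02} reads
\begin{equation}\label{eq:loc}
\sum_i(-1)^i\ch H^i(H_N,\cG)=\sum_{\mu\vdash N}\frac{T_\mu}{w_\mu}\,\ch\cG|_{I_\mu},
\end{equation}
where $\ch$ denotes the bigraded Hilbert series. We have $\ch B|_{I_\mu}=B_\mu$.

Let $d(\lambda)$ be the number of cells on the main diagonal of $\lambda$. Then
\begin{equation}\label{eq:iota}
\iota(\lambda)+\iota(\lambda')+d(\lambda)=|\lambda| .
\end{equation}
Let $W$ be a super vector space with even part $W_0$ and odd part $W_1$, and let $\Sym_N$ act on $W^{\otimes N}$ with the usual signs. By Berele and Regev \cite{BR},
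\begin{equation}\label{eq:super}
\Hom_{\Sym_N}(V_\lambda,W^{\otimes N})\cong\bigoplus_{\nu\subseteq\lambda}\mathbb S_\nu(W_0)\otimes\mathbb S_{\lambda'/\nu'}(W_1),
\end{equation}
where $\mathbb S$ denotes a Schur functor. This space vanishes if $\lambda_{\dim W_0+1}>\dim W_1$.

\subsection{Two dimension estimates}

\begin{lemma}\label{lem:order}
The locus $\{I\in Z_N: I\subseteq\m^d\}$ has dimension at most $N-d$.
\end{lemma}

\begin{proof}
Consider the ideals with a fixed Hilbert--Samuel function $(t_0,t_1,\dots)$ and order $m\geq d$. By Iarrobino \cite{Ia}, they form a variety of dimension $N-\sum_{i\geq m}\binom{t_{i-1}-t_i+1}{2}$. The differences $t_{i-1}-t_i$ for $i\geq m$ are nonnegative and sum to $m$, so this dimension is at most $N-m$.
\end{proof}

For an ideal $I$ of finite colength, put $g(I)=\dim\,(I:\m)/I$. Since $I$ has rank one and projective dimension at most one,
\begin{equation}\label{eq:g}
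\dim\Tor_0^R(I,\CC)=g(I)+1,\qquad\dim\Tor_1^R(I,\CC)=g(I).
\end{equation}
The next bound is known from the Brill--Noether theory of Hilbert schemes \cite{BCJ}. We include a short proof.

\begin{lemma}\label{lem:gens}
The locus $\{I\in H_j:g(I)=g\}$ meets every fiber of the Hilbert--Chow map in dimension at most $j-\binom{g+1}2$.
\end{lemma}

\begin{proof}
The number $g(I)$ depends only on the component of $I$ at the origin, and a component of colength $m$ at another point contributes $m-1$ to the dimension. So it suffices to treat $Z_j$. We induct on $j$, the case $j=0$ being trivial.

For $j>0$ we have $g\geq1$. The ideal $I'=(I:\m)$ lies in $Z_{j-g}$, and $\m I'\subseteq I\subseteq I'$. Put $h=g(I')+1=\dim I'/\m I'$. Then $I$ is determined by $I'$ and a subspace of codimension $g$ in $I'/\m I'$. For each $h\geq g$, these data vary in dimension at most
\[
j-g-\binom h2+g(h-g)=j-\binom{g+1}2-\binom{h-g}2 .\qedhere
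\]
\end{proof}

\section{A reciprocity between two Hilbert schemes}\label{sec:recip}

Fix $N,j\geq1$, and let $A=(\CC^2)^N\times(\CC^2)^j$, with points $(v,u)$. Consider the complexes of $R^{\otimes N}\otimes R^{\otimes j}$-modules
\[
L=\RG(H_N,\,P_N\otimes\cJ_N^{\otimes j}),\qquad L'=\RG(H_j,\,P_j\otimes\cJ_j^{\otimes N}).
\]
We view them as complexes of sheaves on $A$. The group $\Sym_N$ acts on $L$ through $P_N$, and on $L'$ by permuting the factors $\cJ_j$.

\begin{proposition}\label{prop:recip}
There is an isomorphism $L\cong L'$ in $D^b(\mathrm{Coh}\,A)$ that commutes with the action of $\Sym_N$.
\end{proposition}

On characters this is a form of Macdonald--Koornwinder duality \cite{GHT}. The proof follows the uniqueness argument for intermediate extensions of perverse coherent sheaves \cite{AB}.

\begin{proof}
We have $L=\mathbf Rf_*\mathcal N$, where $f\colon X_N\times(\CC^2)^j\to A$ is the natural proper map, $\mathcal N=\cI_1\otimes\dots\otimes\cI_j$, and $\cI_k$ is the pullback of $\cI$ using the point $u_k$. Each $\cI_k$ has projective dimension at most one, and it equals $\cO$ where $u_k\notin\{v_1,\dots,v_N\}$. The $\cI_k$ are flat over $X_N$ and involve different coordinates, so $\mathcal N$ is also their derived tensor product.

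For $a=(v,u)\in A$, let $r(a)$ be $N+j$ minus the number of distinct points among the $v_i$ and $u_k$. Let $c(a)$ be the number of $k$ such that $u_k$ equals some $v_i$. If the distinct points among the $v_i$ have multiplicities $N_1,N_2,\dots$, then
\begin{equation}\label{eq:fiber}
\dim f^{-1}(a)=\sum_b(N_b-1)\le r(a)-c(a).
\end{equation}
Let $U_r$ be the open set $\{a:r(a)\le r\}$, and put $Y_r=U_r\setminus U_{r-1}$. Each connected component of $Y_r$ corresponds to one pattern of coincidences and has codimension $2r$. We prove three statements.

(i) \emph{Near a point with $c(a)\le1$, the map $L\to\mathbf Rf_*\cO=\cO_A$ identifies $L$ with the ideal sheaf of the reduced union $\bigcup_{i,k}\{v_i=u_k\}$.} Near such a point, all but at most one of the $\cI_k$ are trivial. This reduces us to $j=1$. In that case \eqref{eq:JB} and Theorem~\ref{thm:haiman}(b) show that $L$ is the kernel of the surjection $S\otimes R\to R(N,1)$.

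(ii) \emph{For $r\geq2$, the complex $L|_{U_r}$ lies in cohomological degrees at most $r-2$.} Where $c(a)\le1$, this follows from (i). Where $c(a)\geq2$, the fiber of $f$ has dimension at most $r-2$ by \eqref{eq:fiber}.

(iii) \emph{The local cohomology $\mathbf R\underline\Gamma_{Y_r}(L|_{U_r})$ lies in degrees at least $r$.} Let $Y$ be a component of $Y_r$, and let $c$ be the value of $c(a)$ on $Y$. By \eqref{eq:fiber}, the preimage $f^{-1}(Y)$ has codimension at least $2r-(r-c)=r+c$ in the Cohen--Macaulay scheme $X_N\times(\CC^2)^j$. Along this preimage, $\mathcal N$ has projective dimension at most $c$. Hence $\mathbf R\underline\Gamma_{f^{-1}(Y)}\mathcal N$ lies in degrees at least $r$, and so does its derived direct image.

By symmetry, the analogous statements hold for $L'$. Let $K,K'\in\{L,L'\}$ and $r\geq2$. By (ii) and (iii), there is no nonzero morphism from $K|_{U_r}$ to $\mathbf R\underline\Gamma_{Y_r}(K'|_{U_r})$ or to its shift by $[1]$. The localization triangle therefore gives
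\[
\Hom(K|_{U_r},K'|_{U_r})=\Hom(K|_{U_{r-1}},K'|_{U_{r-1}}).
\]
It follows that $\Hom(K,K')=\Hom(K|_{U_1},K'|_{U_1})$. On $U_1$, statement (i) identifies $L$ and $L'$ with the same ideal sheaf, compatibly with $\Sym_N$. This isomorphism and its inverse extend uniquely to $A$. By uniqueness, the extensions are mutually inverse and commute with $\Sym_N$.
\end{proof}

\section{Calculating the Koszul homology of the Procesi bundle}\label{sec:koszul}

Let $\cK=P\otimes\bigwedge^\bullet(\CC^N\otimes\CC^2)$ be the Koszul complex of the $2N$ functions $x_i,y_i$ acting on $P$. It decomposes as
\[
\cK=\bigoplus_{\lambda\vdash N}V_\lambda\otimes\cK_\lambda,
\]
where each $\cK_\lambda$ is a $GL_2$-equivariant complex of vector bundles on $H_N$. We write $\cH_p$ for homology sheaves and $\HH^i$ for hypercohomology. The main result of this section is the following.

\begin{theorem}\label{thm:conc}
Let $\lambda\vdash N$. Then $\cH_p(\cK_\lambda)=0$ for $p\neq\iota(\lambda)$. The sheaf $\cF_\lambda=\cH_{\iota(\lambda)}(\cK_\lambda)$ is supported on $Z_N$, and
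\[
H^i(H_N,\cF_\lambda\otimes B^{\otimes l})=0\qquad\text{for all $i>0$ and $l\geq0$.}
\]
\end{theorem}

We need two lemmas. The first bounds the degrees in which $V_\lambda$ occurs.

\begin{lemma}\label{lem:lower}
We have $\HH^i(H_N,\cK_\lambda\otimes B^{\otimes l})=0$ for $i>-\iota(\lambda)$ and all $l\geq0$.
\end{lemma}

\begin{proof}
By \eqref{eq:JB}, the bundle $B^{\otimes l}$ has a left resolution whose $j$th term is a direct sum of copies of $\cJ^{\otimes j}$. It therefore suffices to show that
\begin{equation}\label{eq:goal}
\HH^i(H_N,\cK_\lambda\otimes\cJ^{\otimes j})=0\qquad\text{for }i>j-\iota(\lambda).
\end{equation}
For $j=0$ this is clear, because $\RG(P)=S$ and so $\RG(\cK)=\CC$, the trivial representation.

Let $j\geq1$. The group in \eqref{eq:goal} is the multiplicity space of $V_\lambda$ in $H^i(L\otimes^{\mathbf L}_S\CC)$. By Proposition~\ref{prop:recip} we may replace $L$ by $L'$. The group then becomes
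\[
\HH^i(H_j,\,P_j\otimes\mathcal C_\lambda),\qquad\text{where }\ \mathcal C=\cJ_j\otimes^{\mathbf L}_R\CC,\quad\mathcal C_\lambda=\Hom_{\Sym_N}(V_\lambda,\mathcal C^{\otimes N}).
\]
The complex $\mathcal C$ is the derived restriction of $\cI$ to $H_j\times\{0\}$, so it is perfect. Let $I\in H_j$ and $g=g(I)$. By \eqref{eq:g}, the derived fiber of $\mathcal C$ at $I$ has dimension $g+1$ in homological degree $0$ and dimension $g$ in degree $1$.

In \eqref{eq:super}, only partitions $\nu$ with at most $g+1$ rows contribute, and $\nu$ contributes in degree $|\lambda/\nu|$. So the derived fiber of $\mathcal C_\lambda$ at $I$ lies in homological degrees at least
\[
\sum_{r>g+1}\lambda_r\ \geq\ \iota(\lambda)-\sum_{r=1}^{g+1}(r-1)\ =\ \iota(\lambda)-\binom{g+1}2 .
\]
By Nakayama's lemma, every $I$ in the support of $\cH_p(\mathcal C_\lambda)$ satisfies $\binom{g(I)+1}2\geq\iota(\lambda)-p$. By Lemma~\ref{lem:gens}, this support meets each fiber of the Hilbert--Chow map in dimension at most $j-\iota(\lambda)+p$. That map is projective with affine target, so
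\[
H^a\big(H_j,P_j\otimes\cH_p(\mathcal C_\lambda)\big)=0\qquad\text{for }a-p>j-\iota(\lambda).
\]
The hypercohomology spectral sequence now gives \eqref{eq:goal}.
\end{proof}

The second lemma bounds the support. Its proof is close to Haiman's proof of triangularity for the fibers of $P$ \cite{Hai01}.

\begin{lemma}\label{lem:support}
The homology of $\cK_\lambda$ is supported on $\{I\in Z_N:I\subseteq\m^{d(\lambda)}\}$.
\end{lemma}

\begin{proof}
The homology is annihilated by all $x_i$ and $y_i$, so it is supported on $Z_N$. Let $I\in Z_N$ have order $m$, meaning that $I\subseteq\m^m$ and $I\not\subseteq\m^{m+1}$. After a linear change of coordinates, we may assume that $R/(I+(x))$ has dimension $m$. Near $I$, the sheaf $B/xB$ is then a quotient of $\cO^m$.

The locus in $X_N$ where all $x_i$ vanish has dimension $N$. Indeed, a configuration with $b$ distinct points on a line varies in $b$ dimensions, and its fiber has dimension $N-b$. Since $X_N$ is Cohen--Macaulay, the $x_i$ form a regular sequence. So $\cK$ is quasi-isomorphic to the Koszul complex $(P/\x P)\otimes\bigwedge^\bullet\CC^N$ of the $y_i$.

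The sheaf $P/\x P$ is a quotient of $(B/xB)^{\otimes N}$. Near $I$, the homology of $\cK$ is therefore a subquotient of
\[
\cO\otimes(\CC^m)^{\otimes N}\otimes\textstyle\bigwedge^\bullet\CC^N\cong\cO\otimes(\CC^{m|m})^{\otimes N}.
\]
By \eqref{eq:super}, the module $V_\lambda$ occurs here only if $\lambda_{m+1}\le m$, that is, only if $d(\lambda)\le m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
The line bundle $\cO(m)$ is a direct summand of $B^{\otimes Nm}$. For large $m$, the sheaves $\cH_p(\cK_\lambda)(m)$ are globally generated and have no higher cohomology. Lemma~\ref{lem:lower} thus shows that $\cH_p(\cK_\lambda)=0$ for $p<\iota(\lambda)$.

The pairing in Theorem~\ref{thm:haiman}(a) gives an isomorphism $P^\vee\cong P(-1)\otimes\mathrm{sgn}$, compatible with the actions of $S$ and $\Sym_N$. The Koszul complex is self-dual, and $\Sym_N$ acts trivially on $\bigwedge^{2N}(\CC^N\otimes\CC^2)$. Hence
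\[
\cK_\lambda^\vee\cong\cK_{\lambda'}(-1)[-2N].
\]
Apply the first paragraph to both $\lambda$ and $\lambda'$. It shows that, over each local ring of $H_N$, the minimal complex of free modules representing $\cK_\lambda$ lies in homological degrees from $\iota(\lambda)$ to $2N-\iota(\lambda')$. By \eqref{eq:iota}, this complex has length at most $N+d(\lambda)$.

By Lemmas~\ref{lem:support} and~\ref{lem:order}, its homology is supported in codimension at least $N+d(\lambda)$. Since $H_N$ is smooth, the acyclicity lemma of Peskine and Szpiro \cite[Lemma~20.11]{Ei} shows that the only homology is in degree $\iota(\lambda)$. Thus $\cK_\lambda\cong\cF_\lambda[\iota(\lambda)]$ in the derived category, and Lemma~\ref{lem:lower} becomes the stated vanishing.
\end{proof}

\begin{corollary}\label{cor:char}
Let $0\le k\le N-1$ and $l\geq0$. The sheaf $\cF_\lambda\otimes\bigwedge^kB'\otimes B^{\otimes l}$ has no higher cohomology, and its space of sections has character
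\[
(-1)^{\iota(\lambda)}\big\langle\Delta_{e_1}^l\nabla s_{\lambda'},\,s_{(N-k,1^k)}\big\rangle .
\]
\end{corollary}

\begin{proof}
The bundle $\bigwedge^kB'\otimes B^{\otimes l}$ is a direct summand of $B^{\otimes(k+l)}$, which gives the vanishing. The alternating sum of the characters of the terms of $\cK_\lambda$ at $I_\mu$ is $\kappa_\mu=\langle\widetilde H_\mu[M\mathsf Y],s_\lambda[\mathsf Y]\rangle$. By \eqref{eq:loc}, the character we want is
\[
(-1)^{\iota(\lambda)}\sum_{\mu\vdash N}\frac{\kappa_\mu}{w_\mu}\,T_\mu\,B_\mu^{\,l}\,e_k[B_\mu-1].
\]
Replace $\mathsf Y$ by $M\mathsf Y$ in the first identity of \eqref{eq:cauchy}, and take the coefficient of $s_\lambda[\mathsf Y]$. This gives $s_{\lambda'}=\sum_\mu(\kappa_\mu/w_\mu)\widetilde H_\mu$. The second identity of \eqref{eq:cauchy} finishes the proof.
\end{proof}

\section{Calculating the Betti numbers}\label{sec:betti}

From now on $N=n+1$. We label the points of $X_N$ by $v_0,v_1,\dots,v_n$, and we view $\Sym_n\subseteq\Sym_N$ as the stabilizer of $0$.

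\subsection{A resolution on the Hilbert scheme}

Let $\fa\subseteq S$ be the ideal generated by the elements
\[
\delta(f)=f(v_0)-\frac1N\sum_{i=0}^nf(v_i),\qquad f\in R,
\]
and put $D_l=R(N,l)/\fa R(N,l)$ for $l\geq0$.

The ideal $\fa$ is also generated by the polarized power sums in the $n$ differences $v_i-v_0$. One inclusion is the Taylor expansion of $f$ at $v_0$. For the other, expand $(x-x_0)^a(y-y_0)^b$ in monomials in $x$ and $y$. In the coordinates $v_0$ and $v_i-v_0$, we thus have $D_0=S/\fa=DR_n\otimes\CC[x_0,y_0]$. Hence
\begin{equation}\label{eq:D0}
T_i\cong\Tor_i^S(D_0,\CC)
\end{equation}
as representations of $\Sym_n\times GL_2$.

Evaluation at $v_0$ is a map $P\otimes B\to P$ of $P$-modules. Let $s\colon P\otimes B'\to P$ be its restriction. The bundle $B'$ is generated by the traceless parts of the polynomials $f\in R$, and $s$ sends the traceless part of $f$ to $\delta(f)$. Let $\mathcal Q=P\otimes\bigwedge^\bullet B'$ be the Koszul complex of $s$.

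\begin{lemma}\label{lem:res}
We have $\RG(H_N,\mathcal Q\otimes B^{\otimes l})\cong D_l$, concentrated in degree $0$.
\end{lemma}

\begin{proof}
The zero set of $s$ in $X_N$ is the locus $v_0=\dots=v_n$. It has dimension $2+(N-1)$, and so it has codimension $n$, which is the rank of $B'$. Since $X_N$ is Cohen--Macaulay, $\mathcal Q$ is a resolution of a sheaf. Therefore $\RG(\mathcal Q\otimes B^{\otimes l})$ lies in cohomological degrees at least $0$.

By Theorem~\ref{thm:haiman}(b), the terms of $\mathcal Q\otimes B^{\otimes l}$ have no higher cohomology. So the same object is computed by the complex of their global sections, which lies in degrees at most $0$. It is thus the cokernel of
\[
H^0(P\otimes B'\otimes B^{\otimes l})\to H^0(P\otimes B^{\otimes l})=R(N,l).
\]
By Theorem~\ref{thm:haiman}(b), the space $R\otimes R(N,l)$ surjects onto the source. Hence the image is $\fa R(N,l)$.
\end{proof}

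\subsection{Degeneration}

Let $\cT=\cK\otimes\bigwedge^\bullet B'$ be the Koszul complex of the $x_i$, the $y_i$ and $s$ together. By Lemma~\ref{lem:res},
\begin{equation}\label{eq:torT}
\Tor_i^S(D_l,\CC)=\HH^{-i}(H_N,\cT\otimes B^{\otimes l}).
\end{equation}

\begin{lemma}\label{lem:split}
The sheaf $\cH_i(\cT)$ has an $\Sym_n\times GL_2$-equivariant filtration whose graded pieces are $\cH_{i-k}(\cK)\otimes\bigwedge^kB'$, for $0\le k\le n$.
\end{lemma}

\begin{proof}
Filter $\cT$ by the subcomplexes $\cK\otimes\bigwedge^{\le k}B'$. This gives an equivariant spectral sequence of sheaves
\[
E^1_{k,p}=\cH_p(\cK)\otimes\textstyle\bigwedge^kB'\ \Longrightarrow\ \cH_{k+p}(\cT).
\]
We must show that all its differentials vanish. This can be checked locally, and without regard to the group action.

Let $U\subseteq H_N$ be an affine open set on which $B'$ has a basis $b_1,\dots,b_n$. Every $\delta(f)$ has zero constant term. Hence each $s(b_r)$ lies in the ideal of $P(U)$ generated by the $x_i$ and $y_i$, and we can write $s(b_r)=\partial h_r$ with $h_r\in\cK(U)$ of degree one.

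The elements $b_r'=b_r-h_r$ are cycles in the differential graded algebra $\cT(U)$. They generate it freely as an exterior algebra over $\cK(U)$, and the products of at most $k$ of them span the $k$th step of the filtration over $\cK(U)$. As a filtered complex, $\cT(U)$ is therefore the tensor product of $\cK(U)$ with the exterior algebra on the $b_r'$, which has zero differential. The spectral sequence of such a complex degenerates at $E^1$.
\end{proof}

We can now calculate $\Tor$ for all the modules $D_l$.

\begin{theorem}\label{thm:general}
For all $i,l\geq0$, there is an isomorphism of $\Sym_n\times GL_2$-modules
\[
\Tor_i^S(D_l,\CC)\cong\bigoplus_{\lambda\vdash n+1}V_\lambda\otimes H^0\Big(H_{n+1},\ \cF_\lambda\otimes\textstyle\bigwedge^{i-\iota(\lambda)}B'\otimes B^{\otimes l}\Big).
\]
Consequently,
\[
\sum_iz^i\Frob_{q,t}\Tor_i^S(D_l,\CC)=\sum_{\lambda\vdash n+1}\sum_{k=0}^n(-1)^{\iota(\lambda)}z^{\iota(\lambda)+k}\big\langle\Delta_{e_1}^l\nabla s_{\lambda'},s_{(n+1-k,1^k)}\big\rangle\,h_1^\perp s_\lambda .
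\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:conc}, we have $\cH_p(\cK)=\bigoplus_{\iota(\lambda)=p}V_\lambda\otimes\cF_\lambda$. By Lemma~\ref{lem:split}, the sheaf $\cH_i(\cT)\otimes B^{\otimes l}$ has a filtration whose graded pieces add up to
\[
\bigoplus_{\lambda\vdash n+1}V_\lambda\otimes\cF_\lambda\otimes\textstyle\bigwedge^{i-\iota(\lambda)}B'\otimes B^{\otimes l}.
\]
These pieces have no higher cohomology, by Corollary~\ref{cor:char}. The same then holds for $\cH_i(\cT)\otimes B^{\otimes l}$, for every $i$. So the right side of \eqref{eq:torT} equals $H^0(\cH_i(\cT)\otimes B^{\otimes l})$, and this space is filtered by the sections of the pieces. The filtration splits because $\Sym_n\times GL_2$ is reductive. The formula for the character follows from Corollary~\ref{cor:char}.
\end{proof}

Taking $l=0$ and using \eqref{eq:D0} gives our main result.

\begin{theorem}\label{thm:main}
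For every $n\geq1$,
\[
\sum_{i} z^i\,\Frob_{q,t}(T_i)=\sum_{\lambda\vdash n+1}\ \sum_{k=0}^{n}(-1)^{\iota(\lambda)}z^{\iota(\lambda)+k}\,
\big\langle\nabla s_{\lambda'},\,s_{(n+1-k,1^k)}\big\rangle\; h_1^\perp s_\lambda .
\]
Each polynomial $(-1)^{\iota(\lambda)}\langle\nabla s_{\lambda'},s_{(n+1-k,1^k)}\rangle$ is the character of a representation of $GL_2$. In particular, every bigraded component of every $T_i$ is the restriction of a representation of $\Sym_{n+1}$.
\end{theorem}

\begin{example}
Write $[m]=(q^m-t^m)/(q-t)$. For $n=2$ we need
\begin{align*}
\nabla s_{111}&=s_3+([2]+[3])s_{21}+([4]+qt)s_{111},\\
\nabla s_{21}&=-qt\,([2]s_{21}+[3]s_{111}),\\
\nabla s_3&=q^2t^2\,(s_{21}+[2]s_{111}).
\end{align*}
Theorem~\ref{thm:main} gives $\Frob T_0=s_2$ and
\begin{align*}
\Frob T_1&=([2]+[3])s_2, &\Frob T_2&=([4]+qt)s_2+qt[2](s_2+s_{11}),\\
\Frob T_3&=qt[3](s_2+s_{11})+q^2t^2s_{11}, &\Frob T_4&=q^2t^2[2]s_{11}.
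\end{align*}
This agrees with a direct computation. The ideal of $DR_2$ is generated by $x_1+x_2$, $y_1+y_2$ and $(x_1-x_2,y_1-y_2)^2$, so its resolution is a Koszul complex tensored with a Hilbert--Burch complex. The term $qt\,s_2$ occurs in both $T_1$ and $T_2$, so it cancels in the alternating sum.
\end{example}

\subsection{Total Betti numbers}

Recall that $E_m(z)=\sum_k\frac1{k+1}\binom mk\binom{m+k}kz^k$ is the Schr\"oder polynomial for $m\geq0$, and that $E_m=0$ for $m<0$.

\begin{corollary}\label{cor:total}
For every $n\geq1$,
\[
\sum_i z^i\dim T_i=\frac1{1+z}\sum_{\lambda\vdash n+1}(-z)^{\iota(\lambda)}\,\dim V_\lambda\cdot\det\big(E_{\lambda_r-r+c}(z)\big)_{1\le r,c\le\ell(\lambda)} .
\]
\end{corollary}

\begin{proof}
Let $\phi$ be the ring homomorphism from symmetric functions to $\CC[z]$ defined by $\sum_m\phi(e_m)w^m=(1+w)/(1-zw)$. It sends the hook $s_{(N-k,1^k)}$ to $(1+z)z^k$, and it kills all other Schur functions of degree $N$.

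At $q=t=1$, the operator $\nabla$ is a ring homomorphism \cite{BGHT}, and it sends $e_m$ to $e_m[(m+1)\mathsf X]/(m+1)$ \cite{GH}. At this specialization,
\[
\phi(\nabla e_m)=\frac1{m+1}\,[w^m]\Big(\frac{1+w}{1-zw}\Big)^{m+1}=E_m(z).
\]
Apply $\phi\circ\nabla$ to $s_{\lambda'}=\det(e_{\lambda_r-r+c})$, and substitute the result in Theorem~\ref{thm:main}.
\end{proof}

The first values of $\dim T_i$ are as follows.
\[
\begin{array}{c|rrrrrrrrr}
 & i=0&1&2&3&4&5&6&7&8\\\hline
n=2&1&5&9&7&2\\
n=3&1&9&32&57&54&26&5\\
n=4&1&14&82&251&441&462&286&97&14
\end{array}
\]

\section{About flow polytopes of threshold graphs}\label{sec:flows}

\subsection{Complete split graphs}

Let $G$ be a graph on $\{0,1,\dots,m\}$, with each edge directed toward its smaller end. An integer flow on $G$ with $p$ nonzero entries $a_e$ has weight $(-M)^{p-m}\prod[a_e]$. The function $\Ehr_{q,t}(G)$ of \cite{LMM} is the total weight of the nonnegative integer flows with netflow $(-m,1,\dots,1)$.

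Let $G_{n,l}$ be the threshold graph obtained from the clique on $\{0,\dots,n\}$ by adding $l$ pairwise nonadjacent vertices, each joined to the whole clique. The modules $D_l$ correspond to these graphs.

\begin{proposition}
We have $\Ehr_{q,t}(G_{n,l})=M\cdot\ch D_l$. Hence
\[
M^n\,\Ehr_{q,t}(G_{n,l})=\sum_i(-1)^i\ch\Tor_i^S(D_l,\CC),
\]
where each term on the right is given by Theorem~\ref{thm:general}.
\end{proposition}

\begin{proof}
Each added vertex sends its unit of flow to a single vertex of the clique, and this does not change the weight. So $\Ehr_{q,t}(G_{n,l})$ is obtained from the symmetric polynomial $z_1\cdots z_n(1+z_1+\dots+z_n)^l$ by replacing each monomial $z^\alpha$ with the total weight of the flows on $K_{n+1}$ with netflow $\alpha_i$ at the vertex $i$.

Wilson \cite[Section~4]{Wi} showed that this replacement sends a symmetric polynomial $F$ to
\[
\sum_{\mu\vdash n+1}\frac{M\,\Pi_\mu}{w_\mu}\,F[B_\mu-1]\,\langle\widetilde H_\mu,h_1^{n+1}\rangle,
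\qquad\text{where }\ \Pi_\mu=\sum_k(-1)^ke_k[B_\mu-1].
\]
Here $F[B_\mu-1]=T_\mu B_\mu^{\,l}$. By Lemma~\ref{lem:res} and \eqref{eq:loc}, the sum equals $M\cdot\ch D_l$. The second formula follows because $\ch S=M^{-n-1}$.
\end{proof}

\subsection{What remains open}

We do not address the positivity conjecture of \cite{LMM} for arbitrary threshold graphs. Our theorem also determines the terms of the minimal resolution of $DR_n$ without giving its differentials. It would be interesting to write these down in terms of nested lattice paths, and to find an action of $\Sym_{n+1}$ on the Koszul homology that is compatible with its algebra structure.

\end{document}
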